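\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,scale={0.74,0.78}]{geometry}
\numberwithin{equation}{section}
\newtheorem{atheo}{Theorem}
\renewcommand{\theatheo}{\Alph{atheo}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\bS}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\nb}[1]{\|#1\|}
\newcommand{\tZ}{\widetilde Z}

\title[First-order collapse of a self-avoiding walk]{Semiflexible self-attracting self-avoiding walk: a first-order collapse transition and the shape of the globule}
\author{Claude}
\date{Autonomous unpublished manuscript}

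\begin{document}

\begin{abstract}
We study the nearest-neighbour self-avoiding walk on $\Z^d$, $d\ge2$, with a weight $\eps$ for each bend and a square-well attraction of strength $\beta$ and finite range $r$ between monomers. The walk is not directed in any way. For small $\eps$ and every $r\ge\eps^{-1}(\log\eps)^2$, we prove that the free energy is not differentiable at some $\beta_c\in(0,\infty)$. The polymer thus has a first-order collapse transition, at which its local density jumps from nearly $0$ to nearly $1$. For every $\beta>\beta_c$, we show that a ring polymer of length $L$ forms a single globule close to a Euclidean ball of volume $L$, and that its partition function has a correction of surface order, whose constant we identify up to a small error.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Model and physical insight}

A polymer whose monomers attract one another is expected to pass from a swollen coil to a compact globule as the attraction grows. For flexible chains the passage should be continuous. For stiff chains, such as DNA, theory and simulation predict a jump \cite{DGO,BG,KOP}. Both predictions assert that the free energy of a self-attracting self-avoiding walk is singular at some temperature. This is known for partially directed and for prudent walks. We prove it here for stiff chains subject to no constraint other than self-avoidance.

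Fix $d\ge2$. A \emph{polygon} is a finite connected subgraph of the nearest-neighbour lattice $\Z^d$ in which every degree is $2$. Its vertices are the \emph{monomers}. For even $L\ge4$, let $\Omega_L$ be the set of polygons with $L$ monomers, the lexicographically smallest of which is the origin. Let $\mathcal W_L$ be the set of self-avoiding walks with $L$ monomers that start at the origin. We use the same letter $\omega$ for a walk or polygon and for its set of monomers. A \emph{bend} is a monomer at which two perpendicular edges of $\omega$ meet, and $b(\omega)$ is the number of bends.

Two monomers attract each other when their distance is at most an integer $r\ge1$. For $S,S'\subset\Z^d$ put
\[
J(S,S')=\frac1{N_r}\,\#\{(x,y)\in S\times S'\colon|x-y|_2\le r\},\qquad N_r=\#\{x\in\Z^d\colon|x|_2\le r\}.
\]
The Hamiltonian is $H(\omega)=J(\omega,\omega)$. Thus $H(\omega)/L\in(0,1]$ is the \emph{local density}: the occupied fraction of the ball of radius $r$ around a monomer, averaged over the monomers. Given a bending weight $\eps\in(0,1]$ and an attraction strength $\beta\ge0$, the partition functions of the ring and of the linear polymer are
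\begin{equation}
Z_{L,\beta}=\sum_{\omega\in\Omega_L}\eps^{b(\omega)}e^{\beta H(\omega)},\qquad
W_{L,\beta}=\sum_{\omega\in\mathcal W_L}\eps^{b(\omega)}e^{\beta H(\omega)} .
\end{equation}
The corresponding probability laws are $P_{L,\beta}$ and $P^{\rm walk}_{L,\beta}$. The persistence length of the chain is of order $1/\eps$. Whenever polygons are concerned, $L$ is even.

\subsection{Free energy and collapse transition}

Rings and linear chains have the same free energy. The following statement is proved in Appendix~\ref{app:free}.

\begin{proposition}\label{prop:free}
For all $\eps\in(0,1]$, $r\ge1$ and $\beta\ge0$, the limits
\[
f(\beta)=\lim_{L\to\infty}\tfrac1L\log Z_{L,\beta}=\lim_{L\to\infty}\tfrac1L\log W_{L,\beta}
\]
exist and agree. The function $f$ is convex with slopes in $[0,1]$, and satisfies $f(\beta)\ge\beta$ and $\eps/2\le f(0)\le2d\eps$. Moreover,
\begin{equation}\label{eq:super}
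Z_{L,\beta}Z_{L',\beta}\le d\eps^{-4}Z_{L+L',\beta},\qquad Z_{L,\beta}\le d\eps^{-4}e^{f(\beta)L}.
\end{equation}
\end{proposition}

A collapse transition is a point at which $f$ is not analytic. It is of first order if $f'$, which is the limiting local density, jumps there. In the partially directed and prudent models, the transition is detected by showing that the \emph{excess free energy} $f(\beta)-\beta$ vanishes for large $\beta$. No such identity should be expected for the self-avoiding walk, because a compact conformation gains entropy from a positive density of defects. For contact attraction on $\Z^2$, P\'etr\'elis and Torri \cite{PT} proved that indeed $f(\beta)>\beta$ for all $\beta$. A singularity must therefore be found without a formula for $f$ on either side of it.

\subsection{Main results}

Theorem~\ref{thA} concerns the transition. Theorems~\ref{thB} and~\ref{thC} concern the collapsed phase. In all three, $d\ge2$ and $\delta\in(0,\frac12)$ are arbitrary, and we assume that
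\begin{equation}\label{eq:hyp}
0<\eps\le\eps_0\qquad\text{and}\qquad r\ge\eps^{-1}(\log\eps)^2,
\end{equation}
where $\eps_0>0$ is a sufficiently small constant depending only on $d$ and $\delta$. The parameters $\eps$ and $r$ stay fixed as $L\to\infty$.

\subsubsection{\bf A jump of the density}

\begin{atheo}[First-order transition]\label{thA}
There exists $\beta_c\in(0,\infty)$ at which the one-sided derivatives of $f$ satisfy
\[
f'(\beta_c^-)\le\delta\qquad\text{and}\qquad f'(\beta_c^+)\ge1-\delta .
\]
Moreover, $|\beta_c-f(0)|\le\delta f(0)$.
\end{atheo}

By convexity, $\beta_c$ is unique. It separates a dilute phase from a collapsed phase, with nothing in between.

\begin{corollary}\label{cor:density}
Under $P_{L,\beta}$ and under $P^{\rm walk}_{L,\beta}$, outside an event of probability exponentially small in $L$, the local density is at most $2\delta$ if $\beta<\beta_c$, and at least $1-2\delta$ if $\beta>\beta_c$.
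\end{corollary}

\begin{remark}
On the basis of simulations with small stiffness and range, Zhu, Diamant and Andelman \cite{ZDA} suggest that the collapse becomes a gradual crossover, even for infinite chains, once the range of attraction exceeds the persistence length. Theorem~\ref{thA} shows that this cannot be a general rule. For a square well and a sufficiently stiff chain, the jump is present however large the range is.
\end{remark}

\subsubsection{\bf Path properties inside the collapsed phase}

Let $v_k$ be the volume of the unit ball of $\R^k$, and put
\[
\sigma=\frac{d\,v_{d-1}}{(d+1)\,v_d^{1-1/d}} .
\]

\begin{atheo}[Surface correction]\label{thB}
For every $\beta>\beta_c$ and all sufficiently large $L$,
\[
e^{f(\beta)L-(\sigma+\delta)\beta rL^{1-1/d}}\le Z_{L,\beta}\le e^{f(\beta)L-(\sigma-\delta)\beta rL^{1-1/d}} .
\]
\end{atheo}

\begin{atheo}[Shape of the globule]\label{thC}
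For every $\beta>\beta_c$,
\[
\lim_{L\to\infty}P_{L,\beta}\Big(\big|\omega\,\triangle\,(\mathcal B\cap\Z^d)\big|\le\delta L\ \text{ for some Euclidean ball $\mathcal B$ of volume }L\Big)=1 .
\]
\end{atheo}

A correction of order $L^{1-1/d}$ in the collapsed phase was predicted by Owczarek, Prellberg and Brak \cite{OPB}. Both theorems hold in the whole collapsed phase, arbitrarily close to $\beta_c$.

\begin{remark}
The hypothesis \eqref{eq:hyp} is essential to our proof, which does not cover flexible chains or nearest-neighbour attraction. Below $\beta_c$ we show that the density is small, but not that the polymer is a swollen coil, so a further transition inside the dilute phase is not excluded. Theorems~\ref{thB} and~\ref{thC} are proved for rings only, and their error $\delta$ tends to $0$ with $\eps$, not with $1/L$.
\end{remark}

\subsection{Relationship to earlier work}

The interacting partially directed walk goes back to Zwanzig and Lauritzen \cite{ZL}, and its transition was located with generating functions in \cite{BGW}. Carmona, Nguyen and P\'etr\'elis \cite{CNP} used a random walk representation to find the exact singularity of the free energy, and to prove that the collapsed polymer forms one bead with a deterministic shape. Our theorems address the same two questions without directedness. With stiffness, the directed model has a first-order transition \cite{OP}. P\'etr\'elis and Torri \cite{PT} proved that the interacting prudent walk has a transition, by a reduction to walks with a general north-east orientation. They list the transition of the interacting self-avoiding walk as the hardest of their open problems.

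For strictly self-avoiding paths with attraction, the free energy of polygons was shown to exist in \cite{TJOW}. The results of Ueltschi \cite{Ue} and of Hammond and Helmuth \cite{HH} concern weak attraction. There are also results for weakly self-avoiding walks \cite{vdHK,BSW}, for walks on the complete graph \cite{BS}, and for self-attracting walks without excluded volume \cite{BP}. We know of no published proof of a singularity of the free energy for an unrestricted self-avoiding walk on $\Z^d$ with a finite-range pair attraction.

Our proof is a contour argument. The coarse-graining at the scale of the interaction is borrowed from the theory of Kac potentials \cite{CP,BZ,LMP}. The separation of small and large contours in a phase that may be unstable is inspired by Zahradn\'{\i}k's form of Pirogov--Sinai theory \cite{Za}. That theory normally controls each pure phase by a cluster expansion, and none is available here. The dilute phase contains the critical self-avoiding walk, and the dense phase carries the non-local constraint of being a single chain. Three ingredients replace the expansions.
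\begin{enumerate}
\item[(i)] A polygon can be cut along any surface and reconnected within a bounded distance of the cut, even if it fills all the space around it. This follows from a matching between two consecutive lattice spheres.
\item[(ii)] The dense phase in a domain of any shape is estimated with a small boundary error. The lower bound comes from Shearer's entropy inequality. The upper bound comes from the lower bound for the complement.
\item[(iii)] The dilute phase is never analysed. It is closed up into a polygon and bounded by \eqref{eq:super}, and the contours adjacent to it are counted along that polygon.
\end{enumerate}
The critical attraction is of order $\eps$, so an interface costs about $\eps r$ per unit area, while reconnecting costs about $\log(1/\eps)$. This is the reason for \eqref{eq:hyp}.

\section{Preparation: the main tools}\label{sec:tools}

This section states the estimates from which the theorems are deduced in Sections~\ref{sec:order} and~\ref{sec:geo}. The longer proofs are postponed to Sections~\ref{sec:contour}--\ref{sec:rewire}.

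The letters $c,C,C_1,\dots$ denote positive constants depending only on $d$. We fix $\zeta>0$, sufficiently small in terms of $d$ and $\delta$, and set
\[
\eta=\zeta^6,\qquad\eps_0=e^{-1/\eta},\qquad\tau=\beta r^d,\qquad K=\zeta^2\tau,\qquad\mu=f(\beta)-\beta\in[0,2d\eps].
\]
Until the end of Section~\ref{sec:dense} we assume \eqref{eq:hyp} and $\beta\ge\eps/4$. Then
\begin{equation}\label{eq:sizes}
\log(1/\eps)+\beta+1\le C\eta\beta r,\qquad K\ge r\ge1/\eps,\qquad\eps^{5/4}+r^{-1}\le2\eta^2\eps .
\end{equation}
Distances are in the supremum norm, except in the definition of $J$. A set of sites is \emph{connected} if it is connected when sites at distance $1$ are joined.

The \emph{exposure} of a finite set $S$ to the solvent is $\cE(S)=J(S,S^c)=|S|-J(S,S)$. It satisfies $\cE(S)\le|S|$ and
\begin{equation}\label{eq:exposure}
\begin{gathered}
\cE(S\triangle S')\le\cE(S)+\cE(S'),\\
\cE(S\cup S')=\cE(S)+\cE(S')-2J(S,S')\quad\text{if }S\cap S'=\emptyset .
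\end{gathered}
\end{equation}
We work with the weights
\begin{equation}\label{eq:w}
w(\omega)=\eps^{b(\omega)}e^{-\mu|\omega|-\beta\cE(\omega)},\qquad\tZ_L=\sum_{\omega\in\Omega_L}w(\omega)=e^{-f(\beta)L}Z_{L,\beta}.
\end{equation}
By \eqref{eq:super}, the polygons of all lengths contained in a finite set $S$ satisfy
\begin{equation}\label{eq:poly}
\sum_{\omega\subset S}w(\omega)\le d\eps^{-4}|S|^2 .
\end{equation}

\subsection{Cutting and reconnecting a polygon}

\begin{proposition}[Rewiring]\label{prop:rewire}
There exists $R=R(d)$ with the following property. Let $T_1,\dots,T_k$ be finite connected sets of sites at mutual distances larger than $2R$. Let $F$ be a finite union of disjoint self-avoiding paths whose ends all lie in $\bigcup_jT_j$. Form the multigraph on $\{1,\dots,k\}$ that has an edge $ij$ for each path from $T_i$ to $T_j$, and suppose that it is connected with even degrees. Then some polygon comes within distance $R$ of every $T_j$, and has the same edges as $F$ at every site at distance larger than $R$ from $\bigcup_jT_j$.
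\end{proposition}

A \emph{configuration} on $A\subset\Z^d$ declares finitely many sites of $A$ occupied, and assigns to each of them two of its incident edges. The weight $w$ of a configuration is defined as in \eqref{eq:w}. The \emph{trace} $\omega|_A$ is the configuration induced on $A$ by a polygon $\omega$. Let $\cT(A)$ be the set of traces of polygons that are not contained in $A$. By \eqref{eq:sizes} and \eqref{eq:exposure} we have the following rule.
\begin{equation}\label{eq:surgery}
\parbox{0.85\textwidth}{\emph{If a map changes configurations only on a prescribed set of $n$ sites, then the total weight of its domain is at most $e^{C\eta\beta rn}$ times that of its image.}}
\end{equation}
Indeed, the map is at most $C^n$-to-one, and each site changes the logarithm of the weight by at most $\log(1/\eps)+\mu+\beta$. The rule also holds for the weights $w^+$ defined below, and in the presence of an additional factor in $[e^{-1},1]$ per site.

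A \emph{block} is a cube $rz+\{0,\dots,r-1\}^d$ with $z\in\Z^d$. Two sets \emph{touch} if their distance is at most $1$. Unions of blocks that do not touch are at distance larger than $r$, so they do not interact. For a union of blocks $A$, let $\nb A$ be its number of blocks, and let $\partial A$ be the union of the blocks outside $A$ that touch $A$. We use the following standard fact (see \cite{Ti} or \cite[Appendix B.15]{FV}).
\begin{equation}\label{eq:topo}
\parbox{0.85\textwidth}{\emph{If a union of blocks $D$ and its complement are connected, and one of them is finite, then $\partial D$ is connected.}}
\end{equation}

Let $A$ be a connected union of blocks, finite or with finite complement. A trace on $A$ is \emph{admissible} if it comes from a polygon that visits every component of $A^c$. For such a component $D$, let $T_D$ be the set of sites that touch both $B$ and $B^c$ for some block $B\subset D\cap\partial A$. By \eqref{eq:topo} applied to $D^c$, the set $T_D$ is connected. It contains both endpoints of every edge from $A$ to $D$, and distinct sets $T_D$ are at distance at least $r-1$. The pieces of an admissible trace, taken in the order of the polygon, form a closed tour through all the sets $T_D$. Proposition~\ref{prop:rewire} therefore gives the following.

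\begin{corollary}[Closing a trace]\label{cor:close}
An admissible trace on $A$, extended by vacant sites, can be turned into a polygon that comes within distance $r$ of $D\cap\partial A$ for each component $D$ of $A^c$. The changes are confined to a set of at most $Cr^{d-1}\nb{\partial A}$ sites, which depends only on $A$ and lies within distance $r$ of $\partial A$.
\end{corollary}

\subsection{The dense ensemble}

A dilute stiff chain has a free energy of order $\eps$ per monomer. The next lemma, proved in Appendix~\ref{app:entropy}, shows that the free energy per \emph{site} is much smaller. It is the only place where stiffness is exploited.

\begin{lemma}\label{lem:entropy}
For every block $B$, we have $\sum_{F\in\cT(B)}\eps^{b(F)}\le\exp(C\eta^2\eps r^d)$.
\end{lemma}

Inside the globule it is the vacancies that cost energy. For a configuration $F$ on a finite set $A$, write $A\setminus F$ for the set of vacant sites, and define for $t\ge0$
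\[
w^+(F)=\eps^{b(F)}e^{-\mu|F|-\beta\cE(A\setminus F)},\qquad Y_t(A)=\sum_{F\in\cT(A)}w^+(F)\,e^{-t|A\setminus F|}.
\]
By \eqref{eq:exposure}, $w^+(F)\le w(F)e^{\beta\cE(A)}$. Suppose that $\cD$ is the set of sites in a convex body of diameter at most $\Delta$, where $\Delta\ge r$. The sites within distance $1$ of the boundary of the body form a connected set of size at most $C\Delta^{d-1}$. Along this set, Proposition~\ref{prop:rewire} with $k=1$ closes every $F\in\cT(\cD)$ into a polygon. With \eqref{eq:poly} and \eqref{eq:surgery}, we get the crude bounds
\begin{equation}\label{eq:crude}
\cE(\cD)\le Cr\Delta^{d-1},\qquad Y_0(\cD)\le\exp(C\beta r\Delta^{d-1}).
\end{equation}

Let $\Lambda_n$ be a cube of $n^d$ blocks, and define the pressure
\[
p(t)=\limsup_{n\to\infty}|\Lambda_n|^{-1}\log Y_t(\Lambda_n).
\]
This function is non-increasing and $1$-Lipschitz. We have $p(0)=0$, by \eqref{eq:crude} and by considering the empty trace. We also have $p(t)\ge-\mu$, by filling $\Lambda_n$ with parallel lines. (These form a trace: prolong them and apply Proposition~\ref{prop:rewire} far from $\Lambda_n$.) Let $t_*$ be the smallest minimizer of $p(t)+\eta t$ on $[0,\infty)$, and put
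\begin{equation}
a=a(\beta)=-p(t_*)-\eta t_*\ge0 .
\end{equation}
Then $t_*\le\mu/\eta\le1$, and $a=0$ if and only if $t_*=0$. One should think of $a$ as the cost per site of maintaining a density of at least $1-\eta$.

\begin{proposition}[Dense ensemble]\label{prop:dense}\

\begin{enumerate}
\item[(i)] Let $A\subset\Z^d$ be finite, and let $A^{(r)}$ be the set of its sites within distance $r$ of $A^c$. For all $t\ge t_*$,
\[
\log Y_t(A)\ge p(t)|A|-\eta\beta|A^{(r)}| .
\]
\item[(ii)] Let $A$ be a finite connected union of blocks, and let $Y^\circ(A)$ be the part of $Y_{t_*}(A)$ that comes from admissible traces. Then
\[
\log Y^\circ(A)\le p(t_*)|A|+C\eta\tau\nb{\partial A}.
\]
\item[(iii)] If $a(\beta)=0$, then $f'(\beta^+)\ge1-2\eta$ and $f(\beta)\le\beta+C\eta^2\eps$.
\end{enumerate}
\end{proposition}

\subsection{Contours}\label{sec:defcontours}

For a block $B$, let $Q(B)$ be the cube of $3^d$ blocks centred at $B$. Given a polygon $\omega$, call $B$ \emph{sparse} if $|Q(B)\cap\omega|\le\zeta|Q(B)|$, \emph{packed} if $|Q(B)\setminus\omega|\le\zeta|Q(B)|$, and \emph{mixed} otherwise. Since $\zeta$ is small, a sparse block never touches a packed one. Also,
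\begin{equation}\label{eq:local}
J(\{x\},\omega)\le C\zeta\ \text{ if $x$ is in a sparse block},\qquad J(\{x\},\omega^c)\le C\zeta\ \text{ if $x$ is in a packed block}.
\end{equation}

The \emph{contours} of $\omega$ are the connected components of $\bigcup_{B\text{ mixed}}Q(B)$. The \emph{holes} of a contour $\Gamma$ are the bounded components of $\Gamma^c$. Its \emph{filling} is the union of $\Gamma$ and its holes, and its \emph{volume} $v(\Gamma)$ is the number of blocks in the filling. The filling meets at most $\nb\Gamma$ rows of blocks in a given direction, each in at most $\nb\Gamma$ blocks, so $v(\Gamma)\le\nb\Gamma^2$. For two distinct contours, either the fillings do not touch, or the filling of one lies in a hole of the other.

Fix an integer $m\ge1$. A contour is \emph{large} if $v(\Gamma)\ge m$, and \emph{small} otherwise. Let $G$ be the union of the large contours. The components of $G^c$ are the \emph{regions}. By \eqref{eq:topo}, a path of blocks that enters a filling can be diverted along the boundary of that filling. This has two consequences.

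First, a hole of a large contour, deprived of the fillings of the large contours inside it, is a region. Every bounded region arises in this way from exactly one hole.

Second, a region remains connected when the fillings of the small contours are removed. The remaining blocks are therefore all sparse or all packed, and we speak of a \emph{minus region} or a \emph{plus region} accordingly. These remaining blocks include all the blocks of the region that touch $G$, since a small contour can neither touch nor surround a large one. The unbounded region is a minus region.

Let $A_-$ and $A_+$ be the unions of the minus and of the plus regions. Set
\[
X=\omega\cap A_-,\qquad V=A_+\setminus\omega,\qquad U=A_+\cup(\omega\cap G).
\]
Thus $U$ is obtained from $\omega$ by emptying the minus regions and filling the plus regions.

\begin{lemma}\label{lem:energy}
There exists $C_1$ such that $(1-C_1\zeta)\cE(U)\ge\zeta^2|G|$ and
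\[
\cE(\omega)\ge\cE(X)+\cE(V)+(1-C_1\zeta)\cE(U)+3\zeta^2|G| .
\]
\end{lemma}

The next proposition is the central estimate. It says that the polymer really pays the interface energy $\beta\cE(U)$, whatever it does on the two sides. Put
\[
a'=\min\{a,\eta\beta/8\},\qquad\xi_m=e^{-K\sqrt m/4}.
\]
If $a>0$, call $\omega$ \emph{$m$-regular} when the fillings of its small contours cover at most $\frac\eta4(|G|+|A_+|)$ sites. If $a=0$, call every polygon $m$-regular.

\begin{proposition}[Contour inequality]\label{prop:contour}
For all $m\ge1$ and $L>r^d$,
\[
\sum_{\omega\in\Omega_L\ m\text{-regular}}w(\omega)\exp\big((1-C_1\zeta)\beta\cE(U)+a'|A_+|\big)\le L^Ce^{\xi_mL}.
\]
\end{proposition}

\section{The order of the phase transition}\label{sec:order}

We prove Theorem~\ref{thA}, assuming the results of Section~\ref{sec:tools}. Proposition~\ref{prop:dense}(iii) shows that the density is high when $a=0$. We now show that it is low as soon as $a>0$, however small $a$ may be.

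\subsection{The density is low when $a>0$}

Put $\theta=\eta\zeta/16$. An integer $v\ge1$ is \emph{abundant} for $\omega\in\Omega_L$ if $\omega$ has at least $\theta L/(r^dv^3)$ contours of volume $v$. If no $v<m$ is abundant, then the fillings of the small contours cover at most $\sum_v\theta L/v^2\le2\theta L$ sites. If $m$ itself is abundant, then Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:abundant}
(1-C_1\zeta)\beta\cE(U)\ge K\nb G\ge\frac{K\theta L}{r^dm^3}\ge\frac{L}{K^dm^3}\ge2\xi_mL .
\end{equation}
Here we used $K\ge r\ge1/\theta$, and the last inequality holds for all $m\ge1$ because $K$ is large.

\begin{lemma}\label{lem:dilute}
If $a(\beta)>0$, then $f'(\beta^-)\le C\zeta$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of $\omega\in\Omega_L$ with at least $\zeta L$ monomers outside the sparse blocks. Choose $m_0$ with $\xi_{m_0}\le a'\zeta/4$. For $\omega\in\mathcal M$, let $m$ be the smallest abundant integer below $m_0$, or $m=m_0$ if there is none. Use this $m$ as the threshold between small and large contours.

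The fillings of the small contours cover at most $2\theta L=\eta\zeta L/8$ sites. Every block that is not sparse lies in one of them or in $G\cup A_+$. Hence $|G|+|A_+|\ge\zeta L/2$, and $\omega$ is $m$-regular. If $m<m_0$, the exponent on the left of the contour inequality is at least $2\xi_mL$, by \eqref{eq:abundant}. If $m=m_0$, it is at least
\[
\zeta^2\beta|G|+a'|A_+|\ge a'\zeta L/2\ge2\xi_{m}L .
\]
Proposition~\ref{prop:contour} now gives
\[
\sum_{\omega\in\mathcal M}w(\omega)\le L^C\sum_{m\le m_0}e^{-\xi_mL}.
\]
Since $\tZ_L=e^{o(L)}$, it follows that $P_{L,\beta}(\mathcal M)\to0$. Outside $\mathcal M$ we have $H(\omega)\le C\zeta L$, by \eqref{eq:local}. By convexity, $f'(\beta^-)$ is at most the lower limit of the mean of $H/L$.
\end{proof}

\subsection{Proof of Theorem \ref{thA} (First-order transition)}

Define
\[
\beta_c=\sup\{\beta\ge\eps/4\colon a(\beta)>0\}.
\]
At $\beta=(1-\delta)f(0)\ge\eps/4$ we have $f(\beta)-\beta\ge\delta f(0)\ge\delta\eps/2$. So $a(\beta)>0$, by Proposition~\ref{prop:dense}(iii), and $\beta_c\ge(1-\delta)f(0)$. Whenever $a(\beta)>0$, Lemma~\ref{lem:dilute} and convexity give $\beta\le f(\beta)\le f(0)+C\zeta\beta$. Hence $\beta_c\le(1+\delta)f(0)$.

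The left derivative of a convex function is left-continuous, and its right derivative is right-continuous. Since $a(\beta)=0$ for all $\beta>\beta_c$, Lemma~\ref{lem:dilute} and Proposition~\ref{prop:dense}(iii) yield
\begin{equation}\label{eq:jump}
f'(\beta_c^-)\le C\zeta\le\delta,\qquad f'(\beta_c^+)\ge1-2\eta\ge1-\delta .
\end{equation}
This proves Theorem~\ref{thA}.

Under either polymer law, the mean of $e^{(\beta_c-\beta)H}$ is $e^{(f(\beta_c)-f(\beta))L+o(L)}$. Markov's inequality then gives Corollary~\ref{cor:density}. With \eqref{eq:jump}, it also gives
\begin{equation}\label{eq:lowexposure}
\lim_{L\to\infty}P_{L,\beta}\big(\cE(\omega)\le3\eta L\big)=1,\qquad\beta>\beta_c .
\end{equation}

\section{Geometry of the collapsed phase}\label{sec:geo}

In this section $\beta>\beta_c$, so that $a=t_*=0$. We write $s_L=\beta rL^{1-1/d}$. Theorems~\ref{thB} and~\ref{thC} are deduced from two lemmas, which are proved afterwards.

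\begin{lemma}\label{lem:lower}
For all large $L$, we have $\tZ_L\ge e^{-(\sigma+C\zeta)s_L}$.
\end{lemma}

For $E\subset\R^d$, let $\alpha(E)$ be the infimum of $|E\triangle\mathcal B|/|E|$ over Euclidean balls $\mathcal B$ of volume $|E|$. A set of sites is identified with the union of the unit cubes centred at them.

\begin{lemma}\label{lem:iso}
For every finite $U\subset\Z^d$ with $|U|$ sufficiently large in terms of $r$ and $\zeta$,
\[
\cE(U)\ge(1-C\zeta)\big(1+c\,\alpha(U)^2\big)\,\sigma r|U|^{1-1/d}.
\]
\end{lemma}

\subsection{Proof of Theorems \ref{thB} (Surface correction) and \ref{thC} (Shape of the globule)}

Let $m=\lceil(\log L)^4\rceil$. For $v<m$, we apply Proposition~\ref{prop:contour} and \eqref{eq:abundant} with threshold $v$, together with Lemma~\ref{lem:lower}. This gives
\[
P_{L,\beta}(v\text{ is abundant})\le L^C\exp\Big(Cs_L-\frac{L}{2K^dv^3}\Big).
\]
So, with probability tending to one, no $v<m$ is abundant and the event in \eqref{eq:lowexposure} occurs. Let $\mathcal G$ be the intersection of these two events, and use the threshold $m$ from now on.

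On $\mathcal G$, the sparse blocks contain at most $6\eta L$ monomers, by \eqref{eq:local}, and the fillings of the small contours cover at most $2\theta L$ sites. Therefore
\begin{equation}\label{eq:mostinU}
|\omega\setminus U|=|X|\le\zeta L,\qquad|U|\ge(1-\zeta)L .
\end{equation}
Since $\xi_mL\to0$, Proposition~\ref{prop:contour} reads
\begin{equation}\label{eq:moment}
\sum_{\omega\in\Omega_L}w(\omega)\,e^{(1-C_1\zeta)\beta\cE(U)}\le2L^C .
\end{equation}
On $\mathcal G$ we have $\beta\cE(U)\ge(\sigma-C\zeta)s_L$, by Lemma~\ref{lem:iso} and \eqref{eq:mostinU}. As $\mathcal G$ carries at least half of $\tZ_L$, we get $\tZ_L\le e^{-(\sigma-C\zeta)s_L}$. With Lemma~\ref{lem:lower}, this proves Theorem~\ref{thB}.

By \eqref{eq:moment}, Lemma~\ref{lem:lower} and Markov's inequality, $\beta\cE(U)\le(\sigma+C\zeta)s_L$ with probability tending to one. If $\mathcal G$ also occurs, Lemma~\ref{lem:iso} forces $|U|\le(1+C\zeta)L$ and $\alpha(U)\le C\sqrt\zeta$. Then $|\omega\triangle U|\le C\zeta L$ by \eqref{eq:mostinU}. Hence $\omega$ differs from a ball of volume $L$ in at most $C\sqrt\zeta L$ sites, which proves Theorem~\ref{thC}.\qed

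\subsection{Proof of Lemma \ref{lem:lower}}

We fill a ball that is slightly too big, remove a cap, and adjust the length.

Let $\cD$ be the set of sites in a ball of volume $(1+2\zeta^3)L$. By \eqref{eq:crude}, $Y_0(\cD)\le e^{C_2s_L}$. Define $t$ by $\zeta^3t|\cD|=(C_2+2)s_L$. Since $a=0$, we have $p(t)\ge-\eta t$, and Proposition~\ref{prop:dense}(i) gives $Y_t(\cD)\ge e^{-C\zeta^3s_L}$. The traces with more than $\zeta^3|\cD|$ vacancies contribute at most $e^{-2s_L}$ to $Y_t(\cD)$. All the others have at least $L$ monomers, so
\begin{equation}\label{eq:ball}
\sum_{F\in\cT(\cD)\colon|F|\ge L}w^+(F)\ge e^{-C\zeta^3s_L}.
\end{equation}

Let $\cD_k=\cD\cap\{x_1\le k\}$, and let $C_3$ be a large constant. For $F$ in \eqref{eq:ball}, take the largest integer $k$ such that the restriction $F'$ of $F$ to $\cD_k$ has at most $L-C_3L^{1-1/d}$ monomers. Then $|F'|\ge L-CL^{1-1/d}$, so the cap $\cD\setminus\cD_k$ has at most $3\zeta^3L$ sites. Its diameter is at most $\Delta=C\zeta^{3/(d+1)}L^{1/d}$, and $\Delta^{d-1}\le C\zeta L^{1-1/d}$. By \eqref{eq:crude},
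\[
\beta\cE(\cD\setminus\cD_k)\le C\zeta s_L,\qquad Y_0(\cD\setminus\cD_k)\le e^{C\zeta s_L}.
\]
If $\rho$ is the radius of the ball, $|h|_2\le r$ and $L$ is large, then $|\cD\setminus(\cD+h)|\le(v_{d-1}|h|_2+C)\rho^{d-1}$. Averaging over $h$ gives $\beta\cE(\cD)\le(\sigma+C\zeta)s_L$. Let $F''$ be the restriction of $F$ to the cap. From \eqref{eq:exposure} we obtain
\[
w^+(F)\le e^{C\zeta s_L}w^+(F')\,w^+(F'')\le e^{(\sigma+C\zeta)s_L}w(F')\,w^+(F'').
\]

Sum over $F''$, and close $F'$ into a polygon as in the proof of \eqref{eq:crude}. This changes at most $CL^{1-1/d}$ sites, with a constant that does not depend on $C_3$. By \eqref{eq:surgery} it costs a factor $e^{C\eta s_L}$. For large $C_3$, the length $n$ of the polygon satisfies $4\le L-n\le CL^{1-1/d}$. There are at most $L^C$ choices of $k$, of $n$ and of the position of the polygon. Hence $\tZ_n\ge e^{-(\sigma+C\zeta)s_L}$ for one such $n$.

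Finally, a rectangle of width one shows that $\tZ_{L-n}\ge\eps^4e^{-(\mu+\beta)(L-n)}\ge e^{-\zeta s_L}$. The first inequality in \eqref{eq:super} completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:iso}}

We compare $\cE(U)$ with a perimeter by smoothing, in the spirit of \cite{BBM}. We then use the quantitative isoperimetric inequality of Fusco, Maggi and Pratelli \cite{FMP}: every Borel set $E\subset\R^d$ of finite positive volume satisfies
\begin{equation}\label{eq:FMP}
\operatorname{Per}(E)\ge dv_d^{1/d}|E|^{1-1/d}\big(1+c\,\alpha(E)^2\big).
\end{equation}
Since $\alpha\le2$, we may assume that $\cE(U)\le2\sigma r|U|^{1-1/d}$.

For $h\in\R^d$ let $g(h)=|U\triangle(U+h)|$. This function is subadditive, and $2\cE(U)$ is its average over the lattice vectors with $|h|_2\le r$. If $z$ is such a vector, then a proportion at least $c$ of these $h$ satisfy $|z-h|_2\le r$. Averaging $g(z)\le g(h)+g(z-h)$ over them gives $g(z)\le C\cE(U)$. Moreover $g(se_i)=|s|g(e_i)$ for $|s|\le1$. By subadditivity, $g(z)\le C\cE(U)/\zeta$ for all $z\in\R^d$ with $|z|_2\le r/\zeta$.

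Let $u$ be the convolution of $\mathbf 1_U$ with a standard smooth mollifier of radius $r/\zeta$. The second derivatives of the mollifier have integral zero, so
\[
\int|u-\mathbf 1_U|\le C\cE(U)/\zeta,\qquad\int|\nabla^2u|\le C\zeta r^{-2}\cE(U).
\]
By Taylor's formula, $\int|h\cdot\nabla u|\le g(h)+C\zeta\cE(U)$ when $|h|_2\le r$. For any unit vector $e$, the average of $\frac12|h\cdot e|$ over the lattice vectors with $|h|_2\le r$ is at least $\kappa r-C$, where $\kappa=v_{d-1}/((d+1)v_d)$. Thus
\[
\kappa r\int|\nabla u|\le(1+C\zeta)\cE(U).
\]
By the coarea formula, some level set $E=\{u>s\}$ with $s\in[\zeta,1-\zeta]$ satisfies $\kappa r\operatorname{Per}(E)\le(1+C\zeta)\cE(U)$. For large $|U|$ we also have $|E\triangle U|\le C\cE(U)/\zeta^2\le\zeta|U|$, and hence $|\alpha(E)-\alpha(U)|\le C\zeta$. Since $\sigma=\kappa dv_d^{1/d}$, the lemma follows from \eqref{eq:FMP}.\qed

\section{The contour inequality}\label{sec:contour}

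\subsection{Proof of Lemma \ref{lem:energy}}

Let $B$ be a mixed block and $Q=Q(B)$. We claim that
\[
J(Q\cap\omega,Q\setminus\omega)\ge c\zeta r^d .
\]
Cut $Q$ into boxes with sides between $r/(4d)$ and $r/(2d)$. Two sites interact if they lie in the same box, or in two boxes with a common face. If every box is at least half occupied, then each of the at least $\zeta|Q|$ vacant sites interacts with $cr^d$ monomers of $Q$. The case where every box is at least half vacant is symmetric. Otherwise, a box that is at least half occupied shares a face with one that is at least half vacant. The claim holds in each case.

The set $G$ contains at least $3^{-d}\nb G$ mixed blocks $B$, and $U$ agrees with $\omega$ on each of the cubes $Q(B)$. These cubes overlap at most $3^d$ times, so
\begin{equation}\label{eq:peierls}
\cE(U)\ge c\zeta|G| .
\end{equation}
Since $\omega$ is the disjoint union of $U\setminus V$ and $X$, and $V\subset U$, we have the identity
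\[
\cE(\omega)=\cE(X)+\cE(V)+\cE(U)-2J(X,U\setminus V)-2J(V,U^c).
\]
Consider a pair $(x,y)$ counted by $J(X,U\setminus V)$. Distinct regions do not touch, so $y\in G$. The block $B$ of $x$ therefore touches $G$ and is sparse. Both $x$ and $y$ lie in $Q(B)\cap\omega$, a set of at most $C\zeta r^d$ sites. Summing over $B$ gives $J(X,U\setminus V)\le C\zeta^2|G|$. The same argument, with vacancies and packed blocks, gives $J(V,U^c)\le C\zeta^2|G|$. By \eqref{eq:peierls}, these two errors and the term $3\zeta^2|G|$ are absorbed by $C_1\zeta\cE(U)$ if $C_1$ is large. The first assertion of the lemma also follows from \eqref{eq:peierls}.\qed

\subsection{Proof of Proposition \ref{prop:contour} (Contour inequality)}

The \emph{diagram} of $\omega$ is its family of large contours, together with the signs of the regions. We first sum over the polygons with a given diagram, and then over the diagrams.

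\subsubsection*{Step 1: separating the regions}
Given its diagram, $\omega$ is determined by its traces on $G$ and on the regions. Every contour contains monomers, so the trace on each region is admissible. By Lemma~\ref{lem:energy}, and since $\mu\ge0$,
\begin{equation}\label{eq:factor}
w(\omega)\,e^{(1-C_1\zeta)\beta\cE(U)}\le e^{-3K\nb G}\,\eps^{b(\omega|_G)}\prod_{A\text{ plus}}w^+(\omega|_A)\prod_{A\text{ minus}}w(\omega|_A).
\end{equation}
No block contains $\omega$, because $L>r^d$. By Lemma~\ref{lem:entropy}, the sum of $\eps^{b(\omega|_G)}$ over the possible traces on $G$ is at most $e^{C\eta\tau\nb G}$.

\subsubsection*{Step 2: the plus regions}
We claim that the sum of $\prod_{A\text{ plus}}w^+(\omega|_A)$, over the traces on $A_+$ of the $m$-regular polygons with the given diagram, is at most
\begin{equation}\label{eq:plus}
2\exp\big(-a'|A_+|+C\eta\tau\nb G\big).
\end{equation}
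Note that $\sum_A\nb{\partial A}\le3^d\nb G$. If $a=0$, then $t_*=0$ and the claim follows from Proposition~\ref{prop:dense}(ii). If $a>0$ and $|A_+|\le|G|$, it follows from Lemma~\ref{lem:entropy}, because $a'\le\eta\beta$.

In the remaining case, regularity implies that the fillings of the small contours cover at most $\eta|A_+|/2$ sites. We split the sum in two. By Proposition~\ref{prop:dense}(ii), the traces with $|V|\le\eta|A_+|$ contribute at most
\[
e^{\eta t_*|A_+|}\prod_{A\text{ plus}}Y^\circ(A)\le\exp\big(-a|A_+|+C\eta\tau\nb G\big).
\]
If $|V|>\eta|A_+|$, then at least $\eta|A_+|/2$ sites of $V$ lie in packed blocks, and $\cE(V)\ge\eta|A_+|/4$ by \eqref{eq:local}. By Lemma~\ref{lem:entropy}, such traces contribute at most $\exp((C\eta^2-\eta/4)\beta|A_+|)\le e^{-a'|A_+|}$. This proves \eqref{eq:plus}.

\subsubsection*{Step 3: reduction to a sum over diagrams}
Put $\gamma=e^{-K\sqrt m/2}$ and $\lambda=3^d\gamma$. At most $C^n$ connected unions of $n$ blocks contain a given block $B$, and a large contour has at least $\sqrt m$ blocks. Hence
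\begin{equation}\label{eq:gamma}
\sum_{\Gamma\supset B,\ v(\Gamma)\ge m}e^{-3K\nb\Gamma/4}\le\gamma .
\end{equation}

A polygon in $\Omega_L$ has at most $L/(\zeta r^d)$ mixed blocks, so its contours cover at most $3^dL/\zeta$ sites. A small contour satisfies $v(\Gamma)\le\sqrt m\nb\Gamma$, and the packed blocks cover at most $2L$ sites. Therefore
\begin{equation}\label{eq:lambda}
\lambda(|X|+|A_+|)\le C\lambda\sqrt m\,L/\zeta\le\xi_mL .
\end{equation}

For a plus region put $\Phi(A)=e^{-\lambda|A|}$. For a minus region, let $\Phi(A)$ be the sum of $w(F)e^{-\lambda|F|}$ over the admissible traces $F$ on $A$. For the unbounded region, we keep only the traces whose monomers lie in $[-L,L]^d$. We combine \eqref{eq:factor}, \eqref{eq:plus} and \eqref{eq:lambda} with the inequality $C\eta\tau\le K$. The sum in Proposition~\ref{prop:contour} is then at most $2e^{\xi_mL}\,\Xi$, where
\[
\Xi=\sum_{\text{diagrams in }[-2L,2L]^d}e^{-2K\nb G}\prod_{A}\Phi(A).
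\]
It remains to prove that $\Xi\le L^C$.

\subsubsection*{Step 4: induction over the holes}
Let $D$ be a hole. Let $\Xi_\pm(D)$ be the analogue of $\Xi$ for the part of a diagram inside $D$, with the outermost region in $D$ having sign $\pm$. We show by induction on $|D|$ that
\begin{equation}\label{eq:induction}
\Xi_+(D)+\Xi_-(D)\le\exp\big(3^{-d}K\nb{\partial D}\big).
\end{equation}
Each block of a contour touches at most $3^d$ of its holes. By the induction hypothesis, a contour $\Gamma\subset D$, summed over everything inside its holes, therefore has weight at most $e^{-K\nb\Gamma}$. It remains to sum over the outermost contours $\Gamma_1,\dots,\Gamma_k$ in $D$. Let $A$ be $D$ deprived of their fillings.

For the plus sign we must bound $\sum e^{-\lambda|A|}\prod_ie^{-K\nb{\Gamma_i}}$. Extend this sum to all families with disjoint fillings, inside an arbitrary finite union of blocks. The lexicographically first block either belongs to $A$, or is the first block of a filling and so belongs to the corresponding contour. Remove this block in the first case, and this filling in the second. Since $e^{-\lambda}+\gamma\le1$, an induction on the number of blocks shows that the sum is at most $1$. Thus $\Xi_+(D)\le1$.

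For the minus sign, Corollary~\ref{cor:close} and \eqref{eq:surgery} give
\[
\Phi(A)\le\exp\Big(C\eta\tau\Big(\nb{\partial D}+\sum_i\nb{\Gamma_i}\Big)\Big)\sum_\pi w(\pi)e^{-\lambda|\pi|},
\]
where $\pi$ runs over the polygons that lie within distance $2r$ of $D$ and come within distance $r$ of every $\Gamma_i$. We fix $\pi$ and sum over the contours first. Each of them contains one of at most $3^d|\pi|$ blocks determined by $\pi$. Since $C\eta\tau\le K/4$, \eqref{eq:gamma} bounds the sum over the families of contours by $\exp(3^d\gamma|\pi|)=e^{\lambda|\pi|}$. This cancels the factor $e^{-\lambda|\pi|}$. Using \eqref{eq:poly} and $\nb D\le\nb{\partial D}^2$, we get
\[
\Xi_-(D)\le e^{C\eta\tau\nb{\partial D}}\,d\eps^{-4}\big(Cr^d\nb{\partial D}^2\big)^2 .
\]
As $\eta\tau=\zeta^4K$ and $K\ge r\ge1/\eps$, this proves \eqref{eq:induction}.

The computation for the minus sign applies equally to the unbounded region. There is then no term $\nb{\partial D}$, and $\pi\subset[-3L,3L]^d$. By \eqref{eq:poly}, $\Xi\le d\eps^{-4}(7L)^{2d}\le L^C$.\qed

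\section{Boundary estimates for the dense ensemble}\label{sec:dense}

We prove Proposition~\ref{prop:dense}. For $t>t_*$, let $\nu_n$ be the probability measure on $\cT(\Lambda_n)$ proportional to the terms of $Y_t(\Lambda_n)$, and write $V=\Lambda_n\setminus F$. When working with $\nu_n$, we restrict $n$ to a subsequence along which the upper limit defining $p(t)$ is attained. Jensen's inequality gives $(t-t_*)\,\nu_n(|V|)\le\log Y_{t_*}(\Lambda_n)-\log Y_t(\Lambda_n)$. By the definition of $t_*$,
\begin{equation}\label{eq:vacancies}
\limsup_n\frac{\nu_n(|V|)}{|\Lambda_n|}\le\frac{p(t_*)-p(t)}{t-t_*}\le\eta .
\end{equation}
This is all that we need to know about $\nu_n$.

\subsection{Proof of (i) (Lower bound)}

By continuity we may take $t>t_*$. Let $A_x=A+x$, and let $\operatorname{Ent}$ denote Shannon entropy under $\nu_n$. If $A_x\subset\Lambda_n$, then $F|_{A_x}\in\cT(A_x)$, and the Gibbs variational inequality gives
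\begin{equation}\label{eq:gibbs}
\log Y_t(A)\ge\operatorname{Ent}(F|_{A_x})+\nu_n\big(\log w^+(F|_{A_x})-t|V\cap A_x|\big).
\end{equation}
The corresponding relation for $\Lambda_n$ itself is an equality. We sum \eqref{eq:gibbs} over $x$ and treat the terms in turn.

Shearer's inequality \cite{CGFS} states that, if a family of sets covers each coordinate of a random vector $k$ times, then the entropies of the marginals on these sets add up to at least $k$ times the entropy of the vector. Each site lies in exactly $|A|$ of the sets $A_x$, and only $o(|\Lambda_n|)$ of these sets meet both $\Lambda_n$ and its complement. So the entropies in \eqref{eq:gibbs} add up to at least $|A|\operatorname{Ent}(F)-o(|\Lambda_n|)$. Likewise, the numbers of bends, monomers and vacancies add up to $|A|$ times those of $F$, up to $o(|\Lambda_n|)$.

For the exposure, we have
\[
\cE(V\cap A_x)\le J(V\cap A_x,V^c)+|V\cap(A^{(r)}+x)| ,
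\]
and the sum of the right-hand side over $x$ is at most $|A|\cE(V)+|A^{(r)}||V|$. Altogether,
\[
|\Lambda_n|\log Y_t(A)\ge|A|\log Y_t(\Lambda_n)-\beta|A^{(r)}|\,\nu_n(|V|)-o(|\Lambda_n|).
\]
Divide by $|\Lambda_n|$ and use \eqref{eq:vacancies}.\qed

\subsection{Proof of (ii) (Upper bound)}

Put $q=\nb{\partial A}$. Since $A$ is connected, it fits in a cube with $q$ blocks on each side. Divide $\Lambda=\Lambda_{N(q+2)}$ into $N^d$ equal cubic cells. In each cell, place a copy of $A$ that does not touch the complement of the cell. Let $A'$ be the rest of $\Lambda$. Choose an admissible trace on each copy and an element of $\cT(A')$. By \eqref{eq:exposure}, the product of their weights is at most the weight of the configuration that they form together on $\Lambda$.

We turn this configuration into an element of $\cT(\Lambda)$ with Proposition~\ref{prop:rewire}. For each copy, take the sets $T_D$ defined before Corollary~\ref{cor:close}. Keep those that correspond to bounded components $D$. Merge the others with the sites that touch both $\Lambda$ and $\Lambda^c$, and make the result into one connected set $T_0$ by adding paths outside the copies and their holes. A total length $CrqN^d$ suffices: take the edges of the cells, and join each copy to them from one of its leftmost blocks.

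Every path of the trace on $A'$ has both ends in $T_0$, or both ends in the same $T_D$. The paths of each copy form a closed tour through $T_0$ and all the holes of that copy. The multigraph is therefore connected with even degrees. We add one fixed path outside $\Lambda$ that has both ends in $T_0$ and goes to a distance larger than $R$ from it. This ensures that the resulting polygon is not contained in $\Lambda$.

The rewiring changes a prescribed set of at most $Cr^{d-1}qN^d+o(N^d)$ sites. By \eqref{eq:surgery},
\[
Y^\circ(A)^{N^d}\,Y_{t_*}(A')\le Y_{t_*}(\Lambda)\exp\big(C\eta\tau qN^d+o(N^d)\big).
\]
The definition of $p$ gives $\log Y_{t_*}(\Lambda)\le p(t_*)|\Lambda|+o(N^d)$. Part (i) gives
\[
\log Y_{t_*}(A')\ge p(t_*)\big(|\Lambda|-N^d|A|\big)-C\eta\tau qN^d-o(N^d).
\]
Take logarithms in the first inequality, divide by $N^d$, and let $N\to\infty$.\qed

\subsection{Proof of (iii)}

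Here $t_*=0$. Fix $t>0$ and $\beta'>\beta$, and mark with a prime the quantities that belong to $\beta'$. Then $\mu'\le\mu$. By Jensen's inequality and $\cE(V)\le|V|$,
\[
\log Y_0'(\Lambda_n)\ge\log Y'_t(\Lambda_n)\ge\log Y_t(\Lambda_n)+(\mu-\mu')\,\nu_n(|F|)-(\beta'-\beta)\,\nu_n(|V|).
\]
The pressure at $t=0$ vanishes for $\beta'$ as well. Using \eqref{eq:vacancies} and then letting $t\downarrow0$, we find $(\mu-\mu')(1-\eta)\le(\beta'-\beta)\eta$. This means that $f(\beta')-f(\beta)\ge(1-2\eta)(\beta'-\beta)$.

In the same way,
\[
\log\sum_{F\in\cT(\Lambda_n)}\eps^{b(F)}\ge\log Y_t(\Lambda_n)+\mu\,\nu_n(|F|),
\]
and Lemma~\ref{lem:entropy} yields $\mu(1-\eta)\le C\eta^2\eps$.\qed

\section{Rewiring self-avoiding paths}\label{sec:rewire}

This section is purely combinatorial. Erasing a ball from a polygon leaves loose ends, and there may be more of them than free sites next to them. Some ends must then be joined at once, and no cycle may be closed in doing so. We show that a large $\ell^1$ ball leaves enough room for this. Write $\bB_n=\{x\in\Z^d\colon|x|_1\le n\}$ and $\bS_n=\{x\in\Z^d\colon|x|_1=n\}$.

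\subsection{A matching between two spheres}

\begin{lemma}\label{lem:matching}
There exist $n=n(d)$ and a subset of $\bS_n$, whose elements we call roots, with the following properties.
\begin{enumerate}
\item[(a)] Each root can be assigned two lattice neighbours in $\bS_{n-1}$, so that no site is assigned to two roots.
\item[(b)] There is an injection $\psi$ that sends each site of $\bS_n$ other than the roots to a lattice neighbour in $\bS_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a prime $P>d$, and let $q=P+2$ and $n=2Pd^4$. If $x_i\ne0$, let $x^{+i}$ and $x^{-i}$ be obtained from $x$ by increasing and by decreasing $|x_i|$ by one. Put $\chi(x)=\sum_ii|x_i|$. A site $x\in\bS_n$ is a root if $\chi(x)\equiv0$ modulo $P$ and at least two of its coordinates have modulus at least $2$.

To such a root we assign $x^{-i}$ and $x^{-j}$, for two of these coordinates $i,j$. If roots $x,z$ are assigned the same site $x^{-i}=z^{-k}$, then $i\equiv k$ modulo $P$, so $i=k$. The $i$-th coordinate of this site is not zero, so $x=z$. This proves (a).

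For (b) we verify Hall's condition. Put $s(x)=\sum_i(|x_i|-q)_+$, which is at least $n/2$ on $\bS_n$. Let each $x\in\bS_n$ distribute a unit mass, by sending $(|x_i|-q)_+/s(x)$ to $x^{-i}$. A site $y\in\bS_{n-1}$ receives $(|y_i|-q+1)/(s(y)+1)$ from $y^{+i}$, for each $i$ with $|y_i|\ge q$. If $k(y)$ is the number of these indices, then $y$ receives in total
\begin{equation}\label{eq:load}
1+\frac{k(y)-1}{s(y)+1}\le1+\frac{2d}{n}\mathbf 1_{\{k(y)\ge2\}} .
\end{equation}
When $|y_i|$ is maximal, the mass that comes from $y^{+i}$ is at least $1/d$.

Let $\mathcal X\subset\bS_n$ contain no root, and let $\mathcal N$ be its set of neighbours in $\bS_{n-1}$. Call $y\in\mathcal N$ \emph{deficient} if $y^{+i}\notin\mathcal X$ for some $i$ with $|y_i|$ maximal. Let $N_0$ be the number of deficient sites.

Suppose that $y\in\mathcal N$ and $k(y)\ge2$. Choose $i$ with $|y_i|$ maximal, and $j\ne i$ with $|y_j|\ge q$. For $0\le l<P$, obtain $y(l)$ from $y$ by increasing $|y_i|$ by $l$ and decreasing $|y_j|$ by $l$. The numbers $\chi(y(l)^{+i})=\chi(y)+i+l(i-j)$ take all residues modulo $P$. So one of the sites $y(l)^{+i}$ is a root, and lies outside $\mathcal X$. Take the first $l$ with $y(l)^{+i}\notin\mathcal X$. Then $y(l)\in\mathcal N$, because either $l=0$ or $y(l)$ is a neighbour of $y(l-1)^{+i}$. Thus $y(l)$ is deficient.

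Each deficient site arises in this way from at most $Pd^2$ sites $y$. Counting the mass sent by $\mathcal X$ with \eqref{eq:load}, we obtain
\[
|\mathcal X|\le|\mathcal N|+\frac{2d}{n}Pd^2N_0-\frac{N_0}{d}=|\mathcal N| .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:rewire} (Rewiring)}

Let $n$ be as in Lemma~\ref{lem:matching}, and put $M=(2n+1)^d$ and $R=M+n+1$. In this proof, a \emph{forest} is a finite graph on sites of $\Z^d$ whose components are paths. It may contain \emph{virtual} edges, which join arbitrary sites, but these will always be far from the sites being modified. Isolated vertices are erased as soon as they appear. An \emph{end} is a vertex of degree one.

\subsubsection*{Step 1: collecting the ends}
We define an operation on forests, described here for the centre $0$. Erase all the vertices in $\bB_{n-1}$. Prolong each end $x\in\bS_n$ that is not a root by the edge from $x$ to $\psi(x)$. Then treat, one at a time, the ends $x\in\bS_n$ that are roots. Let $y,y'$ be the two sites assigned to $x$. If one of them is vacant, prolong $x$ to it. Otherwise both are ends, since no other root has used them. The path that ends at $x$ has only one other end, so one of $y,y'$ lies on a different path. Join $x$ to that one.

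The result is a forest that is unchanged outside $\bB_n$ and has no end on $\bS_n$. Now perform the operation at the successive sites $z_0,\dots,z_l$ of a nearest-neighbour walk, which need not be self-avoiding. Since $z_i+\bB_{n-1}\subset z_{i+1}+\bB_n$, an induction shows that all the ends left in $\bigcup_i(z_i+\bB_n)$ lie in $z_l+\bB_{n-1}$.

\subsubsection*{Step 2: closing up along one set}
Suppose that all the ends of a forest lie in a finite connected set $T$, and that no virtual edge has an endpoint within distance $R$ of $T$. We turn the forest into a single cycle that comes within distance $R$ of $T$, by changes within that distance.

Assume that $0\in T$, and erase all the vertices in the cube $[-M,M]^d$. Let $T'$ consist of the shell $\{|x|_\infty=M+1\}$ and of the sites outside the cube that touch $T$. This set contains all the ends, and it is connected by nearest-neighbour steps. Apply Step 1 along a walk that visits all of $T'$ without leaving it, stops at $-(M+1)e_1$, and then goes straight to the origin. All the ends now lie in $\bB_{n-1}$. In the smaller cube $[n-M,M-n]^d$, only sites within $\ell^1$ distance $n$ of the final segment can be occupied.

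Erase the vertices of this smaller cube that have $x_1>-n$. The ends then lie in the flat window $\{-n\}\times[-n,n]^{d-1}$, and the $M$ translates of the window by $e_1,\dots,Me_1$ are vacant. Fix a Hamiltonian path of the window, and order the ends along it.

While more than two ends remain, prolong all of them by one step $e_1$. Among the first three, two consecutive ones lie on different paths. Join these along the translate of the Hamiltonian path, which meets no other end between them. Each round uses one layer and removes two ends. When two ends remain, prolong and join them in the same way. The result is a single cycle. If there were no ends at all, the forest is empty, and we put a unit square in the vacant layers.

\subsubsection*{Step 3: several sets}
Paths that consist of a single site can be discarded. If no path remains, then $k=1$ and Step 2 applies. Otherwise the multigraph has an Euler tour. Join consecutive paths of the tour by virtual edges. This gives a single cycle, in which each virtual edge lies inside some $T_j$, and each $T_j$ contains a virtual edge. For $j=1,\dots,k$ in turn, remove the virtual edges in $T_j$ and apply Step 2 with $T=T_j$. Each stage restores a single cycle, and changes nothing within distance $R$ of the other sets. At the end no virtual edge is left.\qed

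\appendix

\section{Proof of Proposition \ref{prop:free}}\label{app:free}

Here $\eps\in(0,1]$, $r\ge1$ and $\beta\ge0$ are arbitrary, and implicit constants may depend on them.

For polygons we use the classical concatenation, as in \cite{TJOW}. A polygon has an edge in its rightmost hyperplane $\{x_1=\text{const}\}$, and an edge in its leftmost one. Given two polygons, choose a rightmost edge of the first and a leftmost edge of the second. Make them parallel by exchanging, if necessary, two of the coordinates $2,\dots,d$ in the second polygon. Translate so that they become opposite sides of a unit square, and replace them by the two other sides. This creates at most four bends, and the new Hamiltonian is at least the sum of the old ones. Given the two lengths, the map is at most $d$-to-one. Hence $d^{-1}\eps^4Z_{L,\beta}$ is supermultiplicative. Fekete's lemma gives the existence of $f$ and \eqref{eq:super}, and therefore \eqref{eq:poly}.

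Deleting an edge or a vertex from a polygon shows that $\liminf\frac1L\log W_{L,\beta}\ge f(\beta)$. For the converse, define $w$ on walks by \eqref{eq:w}. For some $x$, the walks of $\mathcal W_L$ that end at $x$ have total weight at least $(2L)^{-d}e^{-f(\beta)L}W_{L,\beta}$. Let $\omega,\omega'$ be two such walks. By averaging, there is a site $z\in[0,L^{2/3}]^d$ with
\[
|\omega\cap(\omega'+z)|\le L^{2-2d/3}\le L^{2/3}.
\]
Let $S$ consist of this intersection and of two shortest paths, one from $0$ to $z$ and one from $x$ to $x+z$. Take the components of the set of sites that touch $S$. As long as two of them are within distance $2R$, join them by a shortest path. The resulting sets $T_j$ have total size $O(L^{2/3})$.

Removing $S$ from $\omega$ and $\omega'+z$ leaves disjoint paths, which form a closed tour through all the $T_j$. Proposition~\ref{prop:rewire} turns them into a polygon. By \eqref{eq:exposure}, its weight is at least $w(\omega)w(\omega')e^{-O(L^{2/3})}$. The pair $(\omega,\omega')$ can be recovered from this polygon if we know $z$, the set $S$, and the edges of each walk at the sites within distance $R$ of $\bigcup_jT_j$. There are $e^{O(L^{2/3}\log L)}$ choices for these data. By \eqref{eq:poly},
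\[
e^{-f(\beta)L}W_{L,\beta}\le e^{O(L^{2/3}\log L)},
\]
so the two free energies agree.

Convexity follows from H\"older's inequality, and the bound on the slopes from $0\le H\le L$. A walk that fills a cube line by line has $o(L)$ bends and exposure $o(L)$, so $f(\beta)\ge\beta$. Comparison with the walks that use only the steps $e_1,e_2$, and with all non-backtracking walks, gives $\log(1+\eps)\le f(0)\le\log(1+(2d-2)\eps)$.\qed

\section{Proof of Lemma \ref{lem:entropy}}\label{app:entropy}

A trace on $B$ is determined by its bends, with their two directions, and by its edges that leave $B$. There are at most $e^{Cr^{d-1}}$ choices for the latter. Put $\ell=\lceil\eps^{-3/4}\rceil$. Call two bends in $B$ \emph{linked} if a straight piece of the polygon with at most $\ell$ steps joins them.

The bends that are linked to another one form chains. A chain of $k\ge2$ bends is specified by its first site, $k+1$ directions and $k-1$ lengths. The total weight of all families of such chains is therefore at most
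\[
\exp\Big(r^d\sum_{k\ge2}(2d)^{k+1}\ell^{k-1}\eps^k\Big)\le\exp(Cr^d\ell\eps^2).
\]

Each remaining bend has two straight arms, each of which is longer than $\ell$ or leaves $B$. Consider those whose arms point in two given directions, say $e_1$ and $e_2$. Cut the planes of $B$ parallel to these directions into rectangles with at most $\ell$ sites on each side. At most $4r^d/\ell^2$ rectangles are needed.

Let $x\ne y$ be two such bends in one rectangle. We cannot have both $x_1\le y_1$ and $x_2\ge y_2$, because the site of the rectangle with coordinates $(y_1,x_2)$ would then have degree at least three. So these bends are strictly increasing in both coordinates, and they are determined by the sets of their first and of their second coordinates. Their total weight in one rectangle is at most
\[
\sum_k\binom\ell k^2\eps^k\le(1+\sqrt\eps)^{2\ell}\le e^{2\ell\sqrt\eps}.
\]
Multiplying over the rectangles and the pairs of directions, we obtain
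\[
\log\sum_{F\in\cT(B)}\eps^{b(F)}\le Cr^d\big(r^{-1}+\ell\eps^2+\sqrt\eps/\ell\big)\le Cr^d\big(r^{-1}+\eps^{5/4}\big).
\]
The lemma follows from \eqref{eq:sizes}.\qed

\begin{thebibliography}{99}

\bibitem{BG} U. Bastolla and P. Grassberger, \emph{Phase transitions of single semistiff polymer chains}, J. Stat. Phys. \textbf{89} (1997); arXiv:cond-mat/9705178.

\bibitem{BS} R. Bauerschmidt and G. Slade, \emph{Mean-field tricritical polymers}, Probab. Math. Phys. \textbf{1} (2020).

\bibitem{BSW} R. Bauerschmidt, G. Slade and B. C. Wallace, \emph{Four-dimensional weakly self-avoiding walk with contact self-attraction}, J. Stat. Phys. \textbf{167} (2017).

\bibitem{BP} M. Biskup and E. B. Procaccia, \emph{Eigenvalue versus perimeter in a shape theorem for self-interacting random walks}, Ann. Appl. Probab. \textbf{28} (2018).

\bibitem{BBM} J. Bourgain, H. Brezis and P. Mironescu, \emph{Another look at Sobolev spaces}, in: Optimal Control and Partial Differential Equations, IOS Press, 2001.

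\bibitem{BZ} A. Bovier and M. Zahradn\'{\i}k, \emph{The low-temperature phase of Kac--Ising models}, J. Stat. Phys. \textbf{87} (1997).

\bibitem{BGW} R. Brak, A. J. Guttmann and S. G. Whittington, \emph{A collapse transition in a directed walk model}, J. Phys. A \textbf{25} (1992).

\bibitem{CNP} P. Carmona, G. B. Nguyen and N. P\'etr\'elis, \emph{Interacting partially directed self avoiding walk. From phase transition to the geometry of the collapsed phase}, Ann. Probab. \textbf{44} (2016); arXiv:1306.4887.

\bibitem{CP} M. Cassandro and E. Presutti, \emph{Phase transitions in Ising systems with long but finite range interactions}, Markov Process. Related Fields \textbf{2} (1996).

\bibitem{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A \textbf{43} (1986).

\bibitem{DGO} S. Doniach, T. Garel and H. Orland, \emph{Phase diagram of a semiflexible polymer chain in a $\theta$ solvent: application to protein folding}, J. Chem. Phys. \textbf{105} (1996).

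\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

\bibitem{FMP} N. Fusco, F. Maggi and A. Pratelli, \emph{The sharp quantitative isoperimetric inequality}, Ann. of Math. \textbf{168} (2008).

\bibitem{HH} A. Hammond and T. Helmuth, \emph{Self-attracting self-avoiding walk}, Probab. Theory Related Fields \textbf{175} (2019); arXiv:1712.07673.

\bibitem{vdHK} R. van der Hofstad and A. Klenke, \emph{Self-attractive random polymers}, Ann. Appl. Probab. \textbf{11} (2001).

\bibitem{KOP} J. Krawczyk, A. L. Owczarek and T. Prellberg, \emph{Polymers with self-attraction and stiffness: a generic phase structure}, arXiv:0807.1395.

\bibitem{LMP} J. L. Lebowitz, A. Mazel and E. Presutti, \emph{Liquid--vapor phase transitions for systems with finite-range interactions}, J. Stat. Phys. \textbf{94} (1999).

\bibitem{OP} A. L. Owczarek and T. Prellberg, \emph{Exact solution of semi-flexible and super-flexible interacting partially directed walks}, J. Stat. Mech. (2007), P11010.

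\bibitem{OPB} A. L. Owczarek, T. Prellberg and R. Brak, \emph{New scaling form for the collapsed polymer phase}, Phys. Rev. Lett. \textbf{70} (1993).

\bibitem{PT} N. P\'etr\'elis and N. Torri, \emph{Collapse transition of the interacting prudent walk}, Ann. Inst. Henri Poincar\'e D \textbf{5} (2018); arXiv:1610.07542.

\bibitem{TJOW} M. C. Tesi, E. J. Janse van Rensburg, E. Orlandini and S. G. Whittington, \emph{Interacting self-avoiding walks and polygons in three dimensions}, J. Phys. A \textbf{29} (1996).

\bibitem{Ti} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem{Ue} D. Ueltschi, \emph{A self-avoiding walk with attractive interactions}, Probab. Theory Related Fields \textbf{124} (2002).

\bibitem{Za} M. Zahradn\'{\i}k, \emph{An alternate version of Pirogov--Sinai theory}, Comm. Math. Phys. \textbf{93} (1984).

\bibitem{ZDA} Y. Zhu, H. Diamant and D. Andelman, \emph{Collapse of a single polymer chain: effects of chain stiffness and attraction range}, arXiv:2601.09908.

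\bibitem{ZL} R. Zwanzig and J. I. Lauritzen, \emph{Exact calculation of the partition function for a model of two dimensional polymer crystallization by chain folding}, J. Chem. Phys. \textbf{48} (1968).

\end{thebibliography}

\end{document}
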